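\documentclass[12pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[margin=2cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lemma}[theo]{Lemma}
\newtheorem{cor}[theo]{Corollary}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{question}[theo]{Question}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\BP}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\dP}{d_{\BP}}
\newcommand{\snu}{{}^*\!\nu}
\newcommand{\cnu}{\check\nu}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\diff}{\,\mathrm{d}}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\im}{Im}

\title{The optimal H\"older exponent of the Lyapunov exponent for random matrix products}
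\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Le Page proved that the top Lyapunov exponent is H\"older continuous near every compactly supported, strongly irreducible and proximal measure. We find the best exponent. In every dimension, the pointwise H\"older exponent is the critical exponent of the mutual Riesz energy of the Furstenberg measure and its dual. On \(\SL(2,\R)\) we also express the best exponent valid in a whole neighbourhood through these two measures; for symmetric laws it is the correlation dimension of the Furstenberg measure. The same method gives the optimal H\"older exponent of the density of states of the one-dimensional Anderson model.
\end{abstract}

\section{Introduction}
Let \(G\) be \(\GL(d,\R)\) or \(\SL(d,\R)\), with \(d\geq2\). All probability measures on \(G\) in this paper have compact support. The \textit{Lyapunov exponent} of such a measure \(\mu\), with convolution powers \(\mu^n\), is
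\[L(\mu):=\lim_{n\to\infty}\frac1n\int\log\|g\|\diff\mu^n(g).\]
We call \(\mu\) \textit{SIP} if it is strongly irreducible and proximal. The first condition means that \(\supp\mu\) preserves no finite union of proper non-zero subspaces. The second means that some product of matrices in \(\supp\mu\) has a simple eigenvalue exceeding all the others in modulus.

Let \(W(\mu,\mu')\) be the least \(\epsilon\) for which \(\mu\) and \(\mu'\) have a coupling with \(\|g-g'\|\leq\epsilon\) almost surely. The \textit{pointwise} and \textit{local H\"older exponents} of \(L\) at \(\mu\) are
\begin{align*}
\alpha(\mu)&:=\sup\{s\in(0,1):|L(\mu')-L(\mu)|=O(W(\mu,\mu')^s)\text{ as }\mu'\to\mu\},\\
\alpha_{\loc}(\mu)&:=\sup\{s\in(0,1):L\text{ is \(s\)-H\"older on some \(W\)-ball around }\mu\}.
\end{align*}
Le Page's theorem \cite{LP89}, in the form given in \cite{BaD19}, says that both are positive when \(\mu\) is SIP. The proof does not reveal their values.

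\begin{question}\label{question}
What are \(\alpha(\mu)\) and \(\alpha_{\loc}(\mu)\) when \(\mu\) is SIP?
\end{question}

Rush \cite{Rus26} recently answered the corresponding question for another classical theorem, Guivarc'h's regularity of the Furstenberg measure \cite{Gui90}, on \(\SL(2,\R)\). He writes the eigenfunction of a transfer operator as a Riesz potential of a dual eigenmeasure. He then shows that H\"older regularity of the potential and a Frostman condition on the measure imply each other, with no loss in the exponent. We apply this idea to Question \ref{question}, which \cite{Rus26} does not consider. The question arises in two settings.

\subsubsection*{Motivation 1: Regularity of Lyapunov exponents}
Much of the work since \cite{LP89} has removed the irreducibility assumption. Tall and Viana \cite{TV20} proved pointwise H\"older continuity for \(d=2\) whenever the top exponent is simple. This was extended to higher dimensions, under a further condition by Barreto, S\'anchez, Tall and Viana \cite{BSTV26}, and in general by Barrientos \cite{Bar26}. Explicit exponents in terms of contraction rates are proposed in \cite{Thi26}. None of these exponents is shown to be the best possible.

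In the other direction, Bezerra and Duarte \cite{BD22} raise the problem of the precise modulus of continuity. They consider finitely supported \(\mu\) on \(\SL(2,\R)\) with \(L(\mu)>0\) which are not uniformly hyperbolic, and bound the local exponent above by \(H(\mu)/L(\mu)\), where \(H\) is the Shannon entropy. Among their questions are the following \cite[Questions 1, 3 and 4]{BD22}; see also \cite[Problem 2]{BP23}.
\begin{enumerate}[label=(\alph*)]
\item Is the sum of the dimensions of the forward and backward stationary measures an upper bound?
\item Does \(H(\mu)/L(\mu)\geq1\) force \(L\) to be Lipschitz near \(\mu\)?
\item Is there a lower bound in terms of quantities of this kind?
\end{enumerate}
To our knowledge, the exponents in Question \ref{question} have not been found for any SIP measure at which they are less than 1.

\subsubsection*{Motivation 2: The Anderson model}
Consider the operator \(\psi(n+1)+\psi(n-1)+V_n\psi(n)\) on \(\ell^2(\mathbb Z)\), where the \(V_n\) are i.i.d., bounded and non-constant. Its integrated density of states \(N\) is H\"older continuous by Le Page's theorem. An argument of Halperin, made rigorous by Simon and Taylor \cite{ST85}, shows that the exponent is small for Bernoulli potentials at strong disorder. At weak disorder, and away from the centre and edges of the band, Bourgain \cite{Bou12} showed that it tends to 1, and Hart and Vir\'ag \cite{HV15} gave a rate. Duarte, Gorodetski and Kleptsyn \cite{DGK25} expressed increments of \(N\) through stationary measures and deduced H\"older continuity from this. We identify the exact exponent for every such potential.

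\subsection{Main results}
Let \(\BP:=\R\BP^{d-1}\). We use the same letter for a point of \(\BP\) and a unit vector representing it, and put \(\dP(x,y):=|x\wedge y|\). For SIP \(\mu\), let \(\nu=\nu_\mu\) be the Furstenberg measure, that is, the unique \(\mu\)-stationary probability measure on \(\BP\). Let \(\snu=\snu_\mu\) be the Furstenberg measure of the law \(\mu^*\) of the transpose \(g^*\). We define
\[\cE_s(\mu):=\iint|\ip wx|^{-s}\diff\snu(w)\diff\nu(x),\qquad\chi(\mu):=\sup\{s\in(0,1):\cE_s(\mu)<\infty\}.\]
Under \(\snu\otimes\nu\), the quantity \(|\ip wx|\) is distributed as the sine of the angle between the top Oseledets line and the complementary Oseledets hyperplane.

\begin{theo}\label{theo:pointwise}
Let \(d\geq2\) and let \(\mu\) be SIP. Then
\[\alpha(\mu)=\chi(\mu),\qquad\alpha_{\loc}(\mu)=\sup\Big\{s\in(0,1):\varlimsup_{\mu'\to\mu}\cE_s(\mu')<\infty\Big\}.\]
\end{theo}

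The second formula refers to all measures near \(\mu\). On \(\SL(2,\R)\) it can be replaced by one involving \(\mu\) alone. Let \(\check\mu\) be the law of \(g^{-1}\) and \(\cnu\) its Furstenberg measure. As \((g^*w)^\perp=g^{-1}(w^\perp)\), the measure \(\cnu\) is the image of \(\snu\) under \(w\mapsto w^\perp\). For \(h\in\SL(2,\R)\) let
\[\cE_s(\mu;h):=\iint\dP(hx,y)^{-s}\diff\nu(x)\diff\cnu(y),\]
so that \(\cE_s(\mu;\Id)=\cE_s(\mu)\), and let
\[\chi_*(\mu):=\sup\{s\in(0,1):h\mapsto\cE_s(\mu;h)\text{ is locally bounded on }\SL(2,\R)\}.\]
We call \(\mu\) \textit{uniformly hyperbolic} if there is \(c>0\) with \(\|g_n\cdots g_1\|\geq ce^{cn}\) for all \(n\) and all \(g_i\in\supp\mu\). In that classical case the Oseledets angle is bounded below near \(\mu\), and \(\alpha_{\loc}(\mu)=1\).

\begin{theo}\label{theo:local}
Let \(G=\SL(2,\R)\) and let \(\mu\) be SIP. Then \(\alpha_{\loc}(\mu)\geq\chi_*(\mu)\), with equality if \(\mu\) is not uniformly hyperbolic. The function \(\chi_*\) is lower semi-continuous. These statements remain true if \(W\) is replaced by the Wasserstein--Hausdorff distance, the sum of the Wasserstein distance \(W_1\) and the Hausdorff distance between the supports.
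\end{theo}

For a probability measure \(\sigma\) on \(\R\BP^1\), the \textit{Frostman dimension} \(\dim_F\sigma\) is the supremum of those \(s\) with \(\sup_x\sigma(B(x,r))=O(r^s)\). The \textit{correlation dimension} \(\dim_2\sigma\) is the supremum of those \(s\) with \(\iint\dP(x,y)^{-s}\diff\sigma\diff\sigma<\infty\).

\begin{cor}\label{cor}
Let \(G=\SL(2,\R)\) and let \(\mu\) be SIP. Then
\[\max\Big\{\dim_F\nu,\ \dim_F\cnu,\ \frac{\dim_2\nu+\dim_2\cnu}2\Big\}\leq\chi_*(\mu)\leq\dim_F\nu+\dim_F\cnu.\]
If \(\mu\) is symmetric, that is \(\check\mu=\mu\), then \(\alpha(\mu)=\alpha_{\loc}(\mu)=\dim_2\nu\).
\end{cor}

The two Frostman dimensions here are the ones computed in \cite{Rus26}. The corollary provides lower bounds of the kind sought in (c). Since Frostman dimension is at most Hausdorff dimension, it also answers (a) positively for the distance \(W\). When \(\mu\) is finitely supported, the perturbations used for this are finitely supported, but they split the atoms of \(\mu\). The next two theorems allow no splitting.

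\begin{theo}\label{theo:tuples}
Let \(\mu=\sum_{i=1}^mp_i\delta_{A_i}\) be an SIP measure on \(\SL(2,\R)\), and regard \(L\) as a function on \(\SL(2,\R)^m\), with the weights \(p_i\) fixed. Its pointwise H\"older exponent at \((A_i)\) is \(\chi(\mu)\). If \(\mu\) is symmetric, its local H\"older exponent at \((A_i)\) is \(\dim_2\nu\).
\end{theo}

For example, let \(\mu_1\) be uniform on \(k\geq2\) free generators of a Schottky group and their inverses. Two points of the limit set whose codings have longest common prefix \(\gamma\) are at distance comparable to \(\|\gamma\|^{-2}\). So the exponent is the critical value of \(s\) for the series \(\sum_\gamma(2k-1)^{-2|\gamma|}\|\gamma\|^{2s}\) over reduced words. It is less than 1, because the limit set has dimension less than 1. The measure \((1-\epsilon)\delta_{\Id}+\epsilon\mu_1\) has the same Furstenberg measure, and hence the same exponent, while \(H/L\geq\log(1/\epsilon)/L(\mu_1)\). The answer to (b) is therefore negative, however large \(H/L\) is.

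For the Anderson model, let \(\mu_E\) be the law of \(\left(\begin{smallmatrix}E-V_0&-1\\1&0\end{smallmatrix}\right)\). It is SIP for every \(E\in\R\) \cite{BL85}. Let \(\Sigma\) be the support of \(\mathrm dN\), which is the almost sure spectrum.

\begin{theo}\label{theo:anderson}
For every \(E\in\R\),
\[\sup\{s\in(0,1):N(E+r)-N(E-r)=O(r^s)\}=\chi(\mu_E).\]
The supremum of the \(s\in(0,1)\) for which \(N\) is \(s\)-H\"older on \(\R\) equals the supremum of those for which \(\sup_{E\in\Sigma}\cE_s(\mu_E)<\infty\). It is at least \(\inf_{E\in\Sigma}\dim_2\nu_{\mu_E}\).
\end{theo}

We do not decide whether these suprema are attained. Nor do we find an analogue of Theorem \ref{theo:local} for \(d\geq3\), or for non-symmetric measures with the weights held fixed.

\subsection{Sketch of the proof}
Section \ref{sec:prelim} introduces the logarithmic potential \(U\) of \(\snu\). It takes the place of the Riesz potentials of \cite{Rus26}, and increments of \(L\) are integrals of \(U\).

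Section \ref{sec:pointwise} treats the pointwise exponent. A perturbation of size \(\epsilon\) has little effect on an orbit unless some block of matrices expands the current vector about \(\epsilon\) times less than it could. The energy \(\cE_s\) bounds the probability of this. For the converse, we perturb each matrix only with probability \(t\). The derivative of \(L\) at \(t=0\) is exactly the logarithmic potential of a measure on \(\R\). Markov's inequality for polynomials bounds this derivative by the oscillation of \(L\). We then pass from regularity of the potential to a Frostman bound, as in \cite{Rus26}; this step is in the appendix. When atoms may not be split, a monotonicity property in dimension two replaces differentiation.

Section \ref{sec:local} treats the local exponent. We measure the overlap of \(\nu\) and \(\cnu\) at a given scale, maximised over their relative positions. A stopping time argument shows that this is submultiplicative. An estimate at a single scale therefore controls all scales, and it survives perturbation of \(\mu\). Conversely, without uniform hyperbolicity, every relative position can be produced by adding a few rare atoms near \(\supp\mu\). The theorems are assembled in Section \ref{sec:conclusion}.

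\section{Preliminaries}\label{sec:prelim}
\subsection{Uniform contraction}
We use the following facts about an SIP measure \(\mu\), which are due to Furstenberg, Guivarc'h, Raugi and Le Page; see \cite[Part A, Chapters III, V and VI]{BL85} and \cite{Gui90}.
\begin{enumerate}[label=(F\arabic*)]
\item The measure \(\nu\) gives no mass to proper subspaces, and \(L(\mu)=\iint\log|gx|\diff\mu(g)\diff\nu(x)\). If \(g_1,g_2,\ldots\) are i.i.d.\ with law \(\mu\), then \(g_1\cdots g_n\nu\) converges almost surely to a Dirac mass. The measure \(\mu^*\) is SIP and \(L(\mu^*)=L(\mu)\).
\item For all small \(\zeta>0\) there is \(n_0\) with \(\sup_{x\neq y}\int(\dP(gx,gy)/\dP(x,y))^\zeta\diff\mu^{n_0}(g)<1\).
\item For some \(s>0\), \(\sup_{x\in\BP}\int|\ip wx|^{-s}\diff\snu(w)<\infty\).
\end{enumerate}
From now on we fix an SIP measure \(\mu_0\) and a compact neighbourhood \(K\subset G\) of its support.

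\begin{lemma}\label{lem:uniform}
There are a weak* neighbourhood \(\cN\) of \(\mu_0\) among the probability measures on \(K\), and constants \(C,c,\zeta>0\), such that for all \(\mu\in\cN\), \(x,y\in\BP\) and \(n\geq0\):
\begin{enumerate}[label=(\roman*)]
\item \(\int\dP(gx,gy)^\zeta\diff\mu^n(g)\leq Ce^{-cn}\dP(x,y)^\zeta\), and likewise for \(\mu^*\);
\item \(\mu\) is SIP, and \(\nu_\mu\) and \(\snu_\mu\) depend continuously on \(\mu\);
\item \(\int|\ip wx|\diff\snu_\mu(w)\geq c\);
\item \(\big|\iint\log|gy|\diff\mu(g)\diff(\mu^n*\delta_x)(y)-L(\mu)\big|\leq Ce^{-cn}\).
\end{enumerate}
\end{lemma}

\begin{proof}
The integrands in (F2) are bounded and equicontinuous on compact subsets of \(G\), so (F2) persists near \(\mu_0\). The supremum in (F2) is submultiplicative in \(n_0\), which gives (i).

Every element of \(\supp\mu_0\) is a limit of elements of \(\supp\mu\) as \(\mu\to\mu_0\). Hence proximality persists, and so does irreducibility, by compactness of the Grassmannians. Suppose that an irreducible \(\mu\) permutes a finite family of proper non-zero subspaces, and choose such a family of the least possible dimension. It has at least two members, and they meet pairwise in \(\{0\}\). Taking \(x\) and \(y\) in different members contradicts (i). So \(\mu\) is SIP. Continuity follows from uniqueness of the stationary measure.

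Part (iii) holds for \(\mu_0\) by (F1) and compactness of \(\BP\), and persists by (ii). Part (iv) follows from (i) and (F1), since the functions \(y\mapsto\log|gy|\), \(g\in K\), are uniformly Lipschitz.
\end{proof}

Every sufficiently small \(W\)-ball around \(\mu_0\) lies in \(\cN\). Constants \(C,c\) may change from line to line, but they never depend on the choice of \(\mu\in\cN\).

\subsection{The logarithmic potential}
For \(\mu\in\cN\) and \(v\in\R^d\setminus\{0\}\), let
\[U_\mu(v):=\int\log|\ip wv|\diff\snu_\mu(w).\]
This function is continuous by (F3), and \(U_\mu(av)=U_\mu(v)+\log|a|\). Benoist and Quint used it, with the identity (\ref{eqn:cohom}) below, to prove the central limit theorem \cite{BQ16}. A counterpart of (\ref{eqn:increment}) for rotation numbers appears in \cite{DGK25}.

\begin{lemma}\label{lem:potential}
For \(\mu,\mu'\in\cN\),
\begin{equation}\label{eqn:increment}
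L(\mu')-L(\mu)=\iint U_\mu(gx)\diff(\mu'-\mu)(g)\diff\nu_{\mu'}(x).
\end{equation}
Moreover, \(|U_\mu(x)-U_\mu(y)|\leq C\) for all unit vectors \(x,y\).
\end{lemma}

\begin{proof}
We have \(\log|\ip w{gv}|=\log|g^*w|+\log|\ip{g^*w/|g^*w|}v|\). Integrating and using (F1) for \(\mu^*\),
\begin{equation}\label{eqn:cohom}
\int U_\mu(gv)\diff\mu(g)=U_\mu(v)+L(\mu).
\end{equation}
By homogeneity of \(U_\mu\) and stationarity of \(\nu_{\mu'}\), we also have \(\iint(U_\mu(gx)-U_\mu(x))\diff\mu'\diff\nu_{\mu'}=L(\mu')\). These two identities give (\ref{eqn:increment}).

Iterating (\ref{eqn:cohom}), and using continuity of \(U_\mu\) with Lemma \ref{lem:uniform}(i), we get
\[U_\mu(x)-U_\mu(y)=\lim_{n\to\infty}\int(\log|gx|-\log|gy|)\diff\mu^n(g).\]
Summing Lemma \ref{lem:uniform}(iv) over \(n\) gives \(|\int\log|gx|\diff\mu^n-nL(\mu)|\leq C\), so the limit is bounded.
\end{proof}

\section{The pointwise exponent}\label{sec:pointwise}
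\subsection{From energy to regularity}
\begin{prop}\label{prop:sufficient}
Let \(0<s<1\), let \(\mu,\mu'\in\cN\), and suppose that \(0<\epsilon:=W(\mu,\mu')<1/2\). Then
\[|L(\mu')-L(\mu)|\leq C\,\cE_s(\mu)\,\epsilon^s\log^3(1/\epsilon).\]
\end{prop}

\begin{proof}
Let \(g\), \(x\), \(w\) be independent with laws \(\mu^n\), \(\nu\), \(\snu\). The direction of \(g^*w\) has law \(\snu\) and is independent of \(x\). Hence
\begin{equation}\label{eqn:block}
\cE_s(\mu)=\E\Big(\frac{|g^*w|}{|\ip w{gx}|}\Big)^s\geq\E\Big(\frac{|g^*w|}{|gx|}\Big)^s\geq c\,\E\Big(\frac{\|g\|}{|gx|}\Big)^s.
\end{equation}
The last step uses Lemma \ref{lem:uniform}(iii) and the bound \(|g^*w|\geq\|g\||\ip wv|\), where \(v\) is a top singular direction in the image of \(g\).

Now let \((g_j,g_j')\) be i.i.d.\ couplings of \(\mu\) and \(\mu'\) with \(\|g_j-g_j'\|\leq\epsilon\), and let \(v_0=v_0'\) be an independent unit vector with law \(\nu\). Put \(v_k:=g_kv_{k-1}\), \(v_k':=g_k'v_{k-1}'\) and
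\[M:=\max_{1\leq j\leq k\leq n}\frac{\|g_k\cdots g_{j+1}\||v_j|}{|v_k|}.\]
The direction of each \(v_j\) has law \(\nu\), so (\ref{eqn:block}) gives \(\E M^s\leq Cn^2\cE_s(\mu)\).

Let \(\Delta_k:=|v_k'-v_k|/|v_k|\) and \(C_0:=\sup_K\|g^{-1}\|\). The identity
\[v_k'-v_k=\sum_{j=1}^kg_k\cdots g_{j+1}(g_j'-g_j)v_{j-1}'\]
shows that \(\Delta_k\leq C_0\epsilon M\sum_{j=1}^k(1+\Delta_{j-1})\) for \(k\leq n\). If \(C_0\epsilon nM\leq1/4\), induction gives \(\Delta_k\leq2C_0\epsilon nM\leq1/2\). Since the two logarithms below are always bounded, we have in every case
\[\Big|\log\frac{|v_n'|}{|v_{n-1}'|}-\log\frac{|v_n|}{|v_{n-1}|}\Big|\leq C\min\{1,\epsilon nM\}\leq C(\epsilon nM)^s.\]
The first logarithm has mean \(L(\mu')+O(e^{-cn})\) by Lemma \ref{lem:uniform}(iv), and the second has mean \(L(\mu)\). So \(|L(\mu')-L(\mu)|\leq C\cE_s(\mu)\epsilon^sn^3+Ce^{-cn}\). We take \(n=\lceil c^{-1}\log(1/\epsilon)\rceil\) and note that \(\cE_s(\mu)\geq1\).
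\end{proof}

\subsection{From regularity to energy}
The next proof uses the regular dependence of \(L\) on probability weights. This phenomenon was discovered by Peres \cite{Per91}; we prove the estimate that we need directly.

\begin{prop}\label{prop:necessary}
Let \(0<s'<s<1\) and \(A,\delta>0\). There is \(C\) with the following property. Suppose that every \(\mu'\) with \(W(\mu,\mu')\leq\delta\) lies in \(\cN\) and satisfies \(|L(\mu')-L(\mu)|\leq AW(\mu,\mu')^s\). Then \(\cE_{s'}(\mu)\leq C\).
\end{prop}

\begin{proof}
Fix \(s''\in(s',s)\) and a matrix \(B\) with \(B^2=0\), so that \(b_\theta:=\Id+\theta B\) has determinant 1. Let \((w,x)\) have law \(\snu\otimes\nu\), and put
\[Z:=\frac{\ip w{Bx}}{\ip wx},\qquad\phi(\theta):=\E\log|1+\theta Z|=\int(U_\mu(b_\theta x)-U_\mu(x))\diff\nu(x).\]
By (F3), \(\E\log(1+|Z|)<\infty\). We claim that \(\phi(\theta)\leq C|\theta|^{s''}\) for all real \(\theta\). For \(|\theta|\) bounded below this is clear, since Lemma \ref{lem:potential} gives \(\phi(\theta)\leq\log\|b_\theta\|+C\).

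Let \(\theta\neq0\) be small, and for \(t\in[0,1]\) put
\[\mu_t:=(1-t)\mu+t\,\delta_{b_\theta}*\mu,\qquad f(t):=L(\mu_t)-L(\mu).\]
Then \(W(\mu,\mu_t)\leq C|\theta|\), so \(\sup_{[0,1]}|f|\leq C|\theta|^s\). By (\ref{eqn:increment}),
\[\frac{f(t)}t=\iint(U_\mu(b_\theta gx)-U_\mu(gx))\diff\mu(g)\diff\nu_{\mu_t}(x).\]
As \(t\to0\) we have \(\nu_{\mu_t}\to\nu\). Homogeneity and stationarity therefore give \(f'(0)=\phi(\theta)\).

The function
\[p_n(t):=\iint\log|gx|\diff\mu_t(g)\diff(\mu_t^{n-1}*\nu)(x)-L(\mu)\]
is a polynomial of degree at most \(n\), and \(|f-p_n|\leq Ce^{-cn}\) on \([0,1]\) by Lemma \ref{lem:uniform}(iv). Markov's inequality states that \(\sup_{[0,1]}|p'|\leq2n^2\sup_{[0,1]}|p|\) for every polynomial \(p\) of degree at most \(n\). We apply it to each term of the expansion \(f=p_n+\sum_{k\geq n}(p_{k+1}-p_k)\). The differentiated series converges uniformly, and
\[|\phi(\theta)|=|f'(0)|\leq Cn^2(|\theta|^s+e^{-cn}).\]
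Taking \(n=\lceil c^{-1}\log(1/|\theta|)\rceil\) proves the claim. By Lemma \ref{lem:frostman}, \(\Pr(|Z|\geq1/r)\leq Cr^{s''}\) for all \(r>0\).

Finally, choose a basis \(B_1,\ldots,B_m\) of the traceless matrices with \(B_i^2=0\). For unit vectors \(w,x\), the functional \(B\mapsto\ip w{Bx}\) has rank one as a matrix, so it is not a multiple of the trace. By compactness, \(\max_i|\ip w{B_ix}|\geq c\). Applying the previous bound to each \(B_i\) gives \(\Pr(|\ip wx|\leq r)\leq Cr^{s''}\), and hence \(\cE_{s'}(\mu)\leq C\).
\end{proof}

\subsection{Perturbations which keep the weights}
In this subsection \(G=\SL(2,\R)\). We identify the real and complex projective lines with \(\R\cup\{\infty\}\) and \(\C\cup\{\infty\}\) by \(X\mapsto X_1/X_2\). For \(z\in\C\) let \(b_z:=\left(\begin{smallmatrix}1&z\\0&1\end{smallmatrix}\right)\), which acts as translation by \(z\), and let
\[\ell(z):=L(\delta_{b_z}*\mu).\]
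The following lemma plays the part of the approximate eigenfunctions of \cite{ST85} and the matchings of \cite{BD22}.

\begin{lemma}\label{lem:rigid}
For each \(T\geq1\) there is \(C\) such that, for \(\mu\in\cN\) and \(0<r<1/2\),
\[\nu\otimes\cnu\{(x,y):\dP(x,y)\leq r,\ y\in[-T,T]\}\leq C\log(1/r)\,(\ell(ir)-\ell(0))+Cr.\]
\end{lemma}

\begin{proof}
We first extend the contraction estimate to complex points. For real unit vectors \(x,x'\), Lemma \ref{lem:uniform}(i) says that \(\int(|gx||gx'|)^{-\zeta}\diff\mu^n\leq Ce^{-cn}\); the case \(x=x'\) follows by continuity. A complex unit vector \(X\) has a real or imaginary part \(a\) with \(|a|\geq1/2\), and \(|gX|\geq|ga|\). Since \(\dP(gX,gx)\leq(|gX||gx|)^{-1}\), there is an integer \(1\leq n\leq C\log(1/r)\) such that
\begin{equation}\label{eqn:complex}
\mu^n\{g:\dP(gX,gx)>r\}\leq r\qquad\text{for all complex \(X\) and real \(x\)}.
\end{equation}

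Let \(q\) be a multiple of \(n\). Let \(g_1,\ldots,g_q\) have law \(\mu\), and let \(x,y\) have laws \(\nu,\cnu\), all independent. For \(t_1,\ldots,t_q\geq0\) put
\[P(t_1,\ldots,t_q):=\det(b_{it_q}g_q\cdots b_{it_1}g_1x,\ y).\]
Consider the projective points
\[\xi_k:=g_kb_{it_{k-1}}g_{k-1}\cdots b_{it_1}g_1x,\qquad\eta_k:=(b_{it_q}g_q\cdots b_{it_{k+1}}g_{k+1})^{-1}y.\]
The first lies in the closed upper half plane and the second in the closed lower half plane. As a function of \(t_k\), \(P\) is a constant multiple of \(\xi_k+it_k-\eta_k\), or is constant if one of the two points is \(\infty\). So \(|P|\) is non-decreasing in each variable. Almost surely \(P(0,\ldots,0)\neq0\).

Starting from zero, raise \(t_n,t_{2n},\ldots,t_q\) to \(r\), in this order, and then raise the remaining variables to \(r\). Consider the moment when \(t_k\) is raised, for \(k\) a multiple of \(n\). Then \(\eta_k\) is real, and the pair formed by \(x_k:=g_k\cdots g_1x\) and \(\eta_k\) has law \(\nu\otimes\cnu\). By (\ref{eqn:complex}) applied to \(g_k\cdots g_{k-n+1}\), we have \(\dP(\xi_k,x_k)\leq r\) with probability at least \(1-r\). If also \(\dP(x_k,\eta_k)\leq r\) and \(|\eta_k|\leq T\), and \(r\) is small in terms of \(T\), then \(|\xi_k-\eta_k|\leq Cr\). On this event \(\log|P|\) increases by at least
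\[\tfrac12\log(1+r^2/|\xi_k-\eta_k|^2)\geq c.\]
Writing \(p\) for the left side of the lemma, we obtain
\[\E\log|P(r,\ldots,r)|-\E\log|P(0,\ldots,0)|\geq c\,\frac qn\,(p-r).\]
The first term is at most \(q\ell(ir)+o(q)\). The second is \(q\ell(0)+O(1)\), by (F1) and (F3). Letting \(q\to\infty\) proves the lemma for small \(r\). For the other \(r\) it is trivial, as monotonicity gives \(\ell(ir)\geq\ell(0)\).
\end{proof}

\section{The local exponent in dimension two}\label{sec:local}
Throughout this section \(G=\SL(2,\R)\). We write \(|J|\) for the length of an arc \(J\subset\BP\), with \(|\BP|=1\). The singular value decomposition gives the following fact.
\begin{itemize}
\item[\((*)\)] Let \(\|u_n\|\to\infty\) and let \(\sigma\) be a non-atomic probability measure. Along a subsequence, \(u_n\sigma\to\delta_p\) for some \(p\), and \(|u_n^{-1}(\BP\setminus J)|\to0\) for every arc \(J\) with \(p\) in its interior.
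\end{itemize}

\subsection{A stopping time decomposition}
Since \(\nu_{\mu_0}\) is non-atomic, weak* convergence to it is uniform on arcs. Thus
\begin{equation}\label{eqn:arcs}
\sup_J|\nu_\mu(J)-\nu_{\mu_0}(J)|\to0\quad\text{as }\mu\to\mu_0,
\end{equation}
and likewise for \(\cnu_\mu\). After shrinking \(\cN\), we can fix \(\delta_1\in(0,1/2)\) such that every arc of length at most \(\delta_1\) has mass at most \(1/2\) for all \(\nu_\mu\) and \(\cnu_\mu\), \(\mu\in\cN\). Put \(\delta_0:=\delta_1/\sup_K\|g\|^2\). We call \(u\in G\) \textit{admissible} for an arc \(J\) if
\[|u^{-1}(\BP\setminus J)|\geq\delta_0.\]
In that case \(u\) is admissible for every subarc of \(J\), and \(au\) is admissible for \(aJ\) for every \(a\in G\).

\begin{lemma}\label{lem:stop}
Let \(\mu\in\cN\), let \(\sigma\) be \(\nu_\mu\) or \(\cnu_\mu\), and let \(u\) be admissible for \(J\). There is a measure \(\pi\) on the set of elements admissible for \(J\), of total mass at most \(2\,u\sigma(J)\), such that
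\[(u\sigma)|_J=\int(v\sigma)|_J\diff\pi(v).\]
\end{lemma}

\begin{proof}
Let \(u_n:=ug_1\cdots g_n\), where the \(g_i\) are i.i.d.\ with law \(\mu\) or \(\check\mu\), respectively. Almost surely \(u_n\sigma\) converges to a Dirac mass \(\delta_\xi\), which forces \(\|u_n\|\to\infty\). Given the first \(n\) steps, \(\xi\) has law \(u_n\sigma\). Define
\[\tau:=\inf\{n\geq0:|u_n^{-1}(\BP\setminus J)|\leq\delta_1\},\]
and let \(\pi\) be the law of \(u_\tau\), restricted to the event \(\tau<\infty\).

The element \(u_\tau\) is admissible for \(J\). For \(\tau=0\) this is the hypothesis. For \(\tau>0\) it holds because one step divides lengths by at most \(\sup_K\|g\|^2\). Almost surely \(\xi\) is not an endpoint of \(J\), so by \((*)\), \(\xi\in J\) implies \(\tau<\infty\). The strong Markov property now gives the formula. Since \(u_\tau\sigma(J)\geq1/2\), evaluating the formula on \(J\) bounds the mass of \(\pi\).
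\end{proof}

\subsection{The overlap numbers}
Let \(I_0:=[0,1]\), and let \(\cD_R\) be its subdivision into \(R\) closed intervals of equal length. We write \(aI\) for the interval concentric with \(I\) and \(a\) times as long, when \(a\) is a number. For \(\mu,\mu'\in\cN\) define
\[S_R(\mu,\mu'):=\sup_{u,v}\sum_{I\in\cD_R}u\nu_\mu(3I)\cdot v\cnu_{\mu'}(3I),\]
where \(u\) and \(v\) range over the elements admissible for \(3I_0\). Peres and Solomyak \cite{PS00} used submultiplicativity of similar sums to prove that \(L^q\) dimensions of self-conformal measures exist.

\begin{lemma}\label{lem:submult}
Let \(u,v\) be admissible for \(3I_0\), and let \(I\in\cD_R\). Then
\begin{equation}\label{eqn:onecell}
\sum_{I'\in\cD_{RR'},\,I'\subset I}u\nu_\mu(3I')\cdot v\cnu_{\mu'}(3I')\leq4\,u\nu_\mu(3I)\cdot v\cnu_{\mu'}(3I)\cdot S_{R'}(\mu,\mu').
\end{equation}
In particular, \(S_{RR'}\leq4S_RS_{R'}\).
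\end{lemma}

\begin{proof}
We have \(3I'\subset3I\subset3I_0\). Apply Lemma \ref{lem:stop} with \(J=3I\) to both measures. For a pair of elements admissible for \(3I\), the corresponding sum is at most \(S_{R'}\). Indeed, the increasing affine map from \(I\) to \(I_0\) is induced by an element of \(G\).
\end{proof}

The next two lemmas compare \(S_R\) with the energies.

\begin{lemma}\label{lem:Stoenergy}
For every compact \(K'\subset G\) there is \(C\) such that, for \(h\in K'\), \(\mu,\mu'\in\cN\) and \(R\geq1\),
\[\nu_\mu\otimes\cnu_{\mu'}\{(x,y):\dP(hx,y)\leq(CR)^{-1}\}\leq CS_R(\mu,\mu').\]
\end{lemma}

\begin{proof}
Cover \(\BP\) by finitely many arcs \(a_jI_0\), with \(a_j\in G\). We take them so short that \(\Id\) and all \(h\in K'\) are admissible for each \(a_j(3I_0)\). Suppose that \(hx\in a_jI_0\) and \(\dP(hx,y)\leq(CR)^{-1}\). If \(C\) is large, then \(a_j^{-1}hx\) and \(a_j^{-1}y\) both lie in \(3I\) for some \(I\in\cD_R\). It remains to use the definition of \(S_R\) with \(u=a_j^{-1}h\) and \(v=a_j^{-1}\), and to sum over \(j\).
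\end{proof}

The admissible elements form an unbounded set, so the reverse comparison needs an argument.

\begin{lemma}\label{lem:energytoS}
If \(0<s<\chi_*(\mu_0)\), then \(S_{2^k}(\mu_0,\mu_0)\leq C2^{-ks}\) for all \(k\geq0\).
\end{lemma}

\begin{proof}
We drop \(\mu_0\) from the notation. Let \(Q\) be the set of pairs \((u,v)\), admissible for \(3I_0\), with \(u\nu(2I_0)\geq1/32\) and \(v\cnu(2I_0)\geq1/32\). This set is bounded. Otherwise, the point \(p\) given by \((*)\) would lie in \(2I_0\), and so in the interior of \(3I_0\), contradicting admissibility.

For \((u,v)\in Q\), the sum in the definition of \(S_{2R}\) is at most
\[C\,\nu\otimes\cnu\{(x,y):\dP(v^{-1}ux,y)\leq C/R\}\leq CR^{-s}\cE_s(\mu_0;v^{-1}u)\leq CR^{-s}.\]
For any other admissible pair, apply (\ref{eqn:onecell}) to the two intervals \(I\in\cD_2\). They satisfy \(3I\subset2I_0\), so the sum is at most \(2\cdot4\cdot\frac1{32}S_R\). Hence
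\[S_{2R}\leq\max\{CR^{-s},S_R/4\},\]
and the lemma follows by induction.
\end{proof}

\begin{prop}\label{prop:open}
Let \(0<s<\chi_*(\mu_0)\). There is a weak* neighbourhood \(\cN'\subset\cN\) of \(\mu_0\) such that, for every compact \(K'\subset G\),
\[\sup_{\mu,\mu'\in\cN'}\ \sup_{h\in K'}\ \iint\dP(hx,y)^{-s}\diff\nu_\mu(x)\diff\cnu_{\mu'}(y)<\infty.\]
\end{prop}

\begin{proof}
Choose \(s'\in(s,\chi_*(\mu_0))\). By Lemma \ref{lem:energytoS}, applied with a slightly larger exponent, there is \(R\geq2\) with \(4S_R(\mu_0,\mu_0)<R^{-s'}\). The set of admissible elements does not depend on the measures, and elements of \(G\) map arcs to arcs. So (\ref{eqn:arcs}) shows that \(4S_R(\mu,\mu')<R^{-s'}\) for all \(\mu,\mu'\) near \(\mu_0\). By Lemma \ref{lem:submult}, \(4S_{R^j}(\mu,\mu')\leq R^{-js'}\) for all \(j\geq1\). Lemma \ref{lem:Stoenergy} completes the proof.
\end{proof}

These lemmas also give a formula which computes \(\chi_*\) from below at finite scales:
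\[\chi_*(\mu_0)=\min\Big\{1,\ \sup_{R\geq2}\frac{-\log4S_R(\mu_0,\mu_0)}{\log R}\Big\}.\]

\subsection{Producing an arbitrary relative position}
For finite supports, the next lemma follows from \cite{ABY10}. We give a proof for compact supports, using Herman's complex rotations \cite{Her83}.

\begin{lemma}\label{lem:generate}
If \(\mu_0\) is not uniformly hyperbolic, then every open set \(\mathcal U\supset\supp\mu_0\) generates \(G\) as a semigroup.
\end{lemma}

\begin{proof}
Let \(O_z\) be the rotation by the angle \(z\in\C\). Choose \(\delta>0\) with \(O_\theta\supp\mu_0\subset\mathcal U\) for real \(|\theta|\leq\delta\). Given \(g_1,\ldots,g_n\in\supp\mu_0\), let \(\rho(z)\) be the spectral radius of \(M(z):=O_zg_n\cdots O_zg_1\).

The group \(G\) preserves the Hermitian forms \(\pm\im(X_1\overline{X_2})\). In an eigenbasis of the rotations they are multiples of \(|a|^2-|b|^2\). So one of them, say \(q\), satisfies \(q(O_zX)\geq e^{2|\im z|}q(X)\) for all \(X\). Applying powers of \(M(z)\) to a vector with \(q(X)>0\) gives \(\rho(z)\geq e^{n|\im z|}\).

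Suppose that \(M(\theta)\) is hyperbolic for all \(\theta\in[-\delta,\delta]\). Then \(\log\rho\) is positive and harmonic on the disc \(|z|<\delta\), and Harnack's inequality gives
\[\log\rho(0)\geq\tfrac13\log\rho(i\delta/2)\geq n\delta/6.\]
This cannot hold for all products, as \(\mu_0\) is not uniformly hyperbolic. So the semigroup generated by \(\mathcal U\) contains an element with trace in \([-2,2]\). The semigroup is open, so it contains an element of finite order, and therefore a neighbourhood of \(\Id\). Since \(G\) is connected, it is all of \(G\).
\end{proof}

\begin{prop}\label{prop:upper}
If \(\mu_0\) is not uniformly hyperbolic, then \(\alpha_{\loc}(\mu_0)\leq\chi_*(\mu_0)\).
\end{prop}

\begin{proof}
Let \(0<s'<s<\alpha_{\loc}(\mu_0)\). Choose \(\delta>0\) such that the closed \(W\)-ball of radius \(3\delta\) around \(\mu_0\) lies in \(\cN\) and \(L\) is \(s\)-H\"older on it. By Proposition \ref{prop:necessary},
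\begin{equation}\label{eqn:nearby}
\cE_{s'}(\mu)\leq C\qquad\text{whenever }W(\mu_0,\mu)\leq2\delta.
\end{equation}

Fix a compact set \(K'\subset G\) and \(t\in(0,1)\). By Lemma \ref{lem:generate} and compactness, there is \(k_0\) such that every \(h\in K'\) can be written as \(h_1\cdots h_k\), with \(k\leq k_0\) and each \(h_i\) within distance \(\delta\) of a point \(a_i\in\supp\mu_0\). Let \(m:=\inf_{a\in\supp\mu_0}\mu_0(B(a,\delta))\), which is positive, and put
\[\mu:=\mu_0+\frac{tm}{k_0}\sum_{i=1}^k\Big(\delta_{h_i}-\frac{\mu_0|_{B(a_i,\delta)}}{\mu_0(B(a_i,\delta))}\Big).\]
Then \(W(\mu_0,\mu)\leq2\delta\), \(\mu\geq(1-t)\mu_0\) and \(\mu\{h_i\}\geq tm/k_0\). By stationarity, for every \(n\),
\begin{equation}\label{eqn:dominate}
\nu_\mu\geq(tm/k_0)^{k_0}(1-t)^n\,h(\mu_0^n*\nu_\mu),\qquad\cnu_\mu\geq(1-t)^n\,\check\mu_0^{\,n}*\cnu_\mu.
\end{equation}

Let \(0<r<1/2\). By Lemma \ref{lem:uniform}(i), there is \(n\leq A\log(1/r)\), with \(A\) depending only on \(\cN\), such that \(\mu_0^n\{g:\dP(gx,gx')>r\}\leq r\) for all \(x,x'\), and likewise for \(\check\mu_0\). So \(\nu_{\mu_0}\) and \(\mu_0^n*\nu_\mu\) can be coupled to lie within distance \(r\), outside an event of probability \(r\). The same holds for the backward measures. Combining this with (\ref{eqn:dominate}) and (\ref{eqn:nearby}),
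\begin{align*}
\nu_{\mu_0}\otimes\cnu_{\mu_0}\{\dP(hx,y)\leq r\}&\leq C(1-t)^{-2n}\,\nu_\mu\otimes\cnu_\mu\{\dP(x,y)\leq Cr\}+2r\\
&\leq Cr^{s'+2A\log(1-t)}.
\end{align*}
Here \(C\) depends on \(t\) and \(K'\), but not on \(h\) or \(r\). Hence \(\chi_*(\mu_0)\geq s'+2A\log(1-t)\). Now let \(t\to0\) and \(s'\to\alpha_{\loc}(\mu_0)\).
\end{proof}

\section{Concluding the proofs}\label{sec:conclusion}
In each proof we take \(\mu_0\) to be the measure in the statement.

\begin{proof}[Proof of Theorem \ref{theo:pointwise}]
Proposition \ref{prop:sufficient} gives \(\alpha(\mu)\geq\chi(\mu)\), and Proposition \ref{prop:necessary} gives the reverse inequality. The constants in both are uniform on \(\cN\). Applying them at every point of a small ball gives the formula for \(\alpha_{\loc}(\mu)\).
\end{proof}

\begin{proof}[Proof of Theorem \ref{theo:local}]
Lower semi-continuity is immediate from Proposition \ref{prop:open}. Let \(s<\chi_*(\mu_0)\), and let \(\mu,\mu'\) lie in the neighbourhood \(\cN'\) given there. By (\ref{eqn:increment}), \(L(\mu')-L(\mu)=\int F\diff(\mu'-\mu)\), where
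\[F(g):=\iint\log|\ip w{gx}|\diff\snu_\mu(w)\diff\nu_{\mu'}(x).\]
For non-zero reals \(a,b\) we have \(|\log|a|-\log|b||\leq s^{-1}|a-b|^s(|a|^{-s}+|b|^{-s})\). Also \(|\ip w{gx}|=|gx|\,\dP(gx,w^\perp)\). So Proposition \ref{prop:open} gives \(|F(g)-F(g')|\leq C\|g-g'\|^s\) on \(K\). By Jensen's inequality,
\[|L(\mu')-L(\mu)|\leq CW_1(\mu,\mu')^s.\]
This proves the lower bound for both distances. The upper bound for \(W\) is Proposition \ref{prop:upper}. It implies the upper bound for the Wasserstein--Hausdorff distance, which is at most \(2W\).
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
Let \(h\) range over a compact set, so that it is uniformly bi-Lipschitz on \(\BP\). The mass \(\nu\otimes\cnu\{\dP(hx,y)\leq r\}\) is at most \(\sup_x\nu(B(x,Cr))\), and at most \(\sup_y\cnu(B(y,r))\). By the Cauchy--Schwarz inequality on a partition into arcs of length comparable to \(r\), it is also at most
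\[C\big(\nu\otimes\nu\{\dP\leq Cr\}\big)^{1/2}\big(\cnu\otimes\cnu\{\dP\leq Cr\}\big)^{1/2}.\]
This proves the three lower bounds.

For the upper bound, let \(M_R\) be the supremum of \(u\nu(3I)\) over \(I\in\cD_R\) and \(u\) admissible for \(3I_0\). As in Lemma \ref{lem:submult}, \(M_{RR'}\leq2M_RM_{R'}\). As in Lemma \ref{lem:Stoenergy}, \(\nu(B(x,(CR)^{-1}))\leq CM_R\). So a single inequality \(2M_R\leq R^{-s}\), with \(R\geq2\), implies \(\dim_F\nu\geq s\). It follows that \(2M_R\geq R^{-\dim_F\nu}\) for every \(R\geq2\).

If \(u\) is admissible for \(3I_0\), then \(u^{-1}\) is \(C\)-Lipschitz on \(2I_0\). Indeed, after composing with a rotation, it maps \(3I_0\) into a fixed bounded interval. Its pole then lies outside \(3I_0\), so its derivative varies by a bounded factor on \(2I_0\). Consequently \(\sup_x\nu(B(x,r))\geq cr^{\dim_F\nu}\) for \textit{all} small \(r\), and likewise for \(\cnu\). Choosing a rotation \(h\) which carries one heavy ball to the other,
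\[\nu\otimes\cnu\{\dP(hx,y)\leq2r\}\geq cr^{\dim_F\nu+\dim_F\cnu}.\]
This proves the upper bound.

If \(\mu\) is symmetric, then \(\cnu=\nu\), and \(\dim_2\nu\leq\chi_*(\mu)\leq\alpha_{\loc}(\mu)\leq\alpha(\mu)=\chi(\mu)=\dim_2\nu\).
\end{proof}

\begin{proof}[Proof of Theorem \ref{theo:tuples}]
Moving each \(A_i\) by at most \(\epsilon\) moves \(\mu\) by at most \(\epsilon\) in the distance \(W\). So the pointwise exponent is at least \(\chi(\mu)\), and the local exponent is at least \(\alpha_{\loc}(\mu)\).

Conversely, suppose that \(L\) is pointwise \(s\)-H\"older at \((A_i)\), with \(s<1\). The tuples \((b_\theta A_i)\) give \(|\ell(\theta)-\ell(0)|\leq C|\theta|^s\) for small real \(\theta\). By Lemmas \ref{lem:poisson} and \ref{lem:rigid},
\[\nu\otimes\cnu\{\dP(x,y)\leq r,\ y\in[-1,1]\}\leq Cr^s\log(1/r).\]
Conjugating \(\mu\) by the rotation through \(\pi/2\) gives the same bound for \(y\notin[-1,1]\). Hence \(\chi(\mu)\geq s\). The statement for symmetric \(\mu\) now follows from Corollary \ref{cor}.
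\end{proof}

\begin{proof}[Proof of Theorem \ref{theo:anderson}]
For \(\mu=\mu_E\), the number \(\ell(z)\) is the Lyapunov exponent at the energy \(E+z\). The Thouless formula \cite{CS83} states that \(\ell(z)=\int\log|E+z-E'|\diff N(E')\) for all \(z\in\C\). Thus
\[\ell(ir)-\ell(0)=\frac12\int\log\Big(1+\frac{r^2}{(E-E')^2}\Big)\diff N(E').\]
For \(0<s<1\), it follows that \(N(E+r)-N(E-r)=O(r^s)\) if and only if \(\ell(ir)-\ell(0)=O(r^s)\).

If \(\cE_s(\mu_E)<\infty\), then Proposition \ref{prop:sufficient} and Lemma \ref{lem:poisson} give the latter bound with any smaller exponent. Conversely, that bound and Lemma \ref{lem:rigid} give
\begin{equation}\label{eqn:window}
\nu\otimes\cnu\{\dP(x,y)\leq r,\ y\in[-T,T]\}\leq Cr^s\log(1/r)
\end{equation}
for each fixed \(T\). To remove the restriction on \(y\), let \(g,x,y'\) be independent with laws \(\mu_E,\nu,\cnu\), and put \(y:=g^{-1}y'\). Both \((x,y)\) and \((gx,y')\) have law \(\nu\otimes\cnu\), and \(\dP(gx,y')\leq C\dP(x,y)\). If \(y\notin[-1,1]\), then \(y'=E-V_0-1/y\) lies in a fixed interval \([-T,T]\). So (\ref{eqn:window}) holds without the restriction, and \(\cE_{s'}(\mu_E)<\infty\) for all \(s'<s\). This proves the first statement.

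All the constants are uniform for \(E\) in the compact set \(\Sigma\). Moreover, \(N\) is \(s\)-H\"older if and only if \(N(E+r)-N(E-r)=O(r^s)\) uniformly for \(E\in\Sigma\). This proves the second statement.

Finally, conjugation by \(\left(\begin{smallmatrix}0&1\\1&0\end{smallmatrix}\right)\) inverts every matrix in \(\supp\mu_E\). So \(\cnu\) is an isometric image of \(\nu\), and Corollary \ref{cor} gives \(\chi_*(\mu_E)\geq\dim_2\nu_{\mu_E}\). The last statement follows from Proposition \ref{prop:open} and compactness of \(\Sigma\).
\end{proof}

\appendix
\section{Logarithmic potentials on the line}
Let \(P_r(\theta):=r/(\pi(\theta^2+r^2))\) be the Poisson kernel. For \(0<s<1\) we have \(\int|\theta|^sP_r(\theta)\diff\theta=C_sr^s\). For \(a\in\C\),
\begin{equation}\label{eqn:poisson}
\int\log|\theta-a|\,P_r(\theta)\diff\theta=\log\big|\operatorname{Re}a+i(r+|\im a|)\big|\geq\log|ir-a|,
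\end{equation}
with equality when \(a\) is real. The first lemma is a logarithmic, one-point version of the converse theorem for Riesz potentials in the appendix of \cite{Rus26}.

\begin{lemma}\label{lem:frostman}
Let \(0<s<1\), and let \(Z\) be a real random variable with \(\E\log(1+|Z|)<\infty\). Suppose that \(\E\log|1+\theta Z|\leq A|\theta|^s\) for all \(\theta\in\R\). Then \(\Pr(|Z|\geq1/r)\leq3C_sAr^s\) for all \(r>0\).
\end{lemma}

\begin{proof}
The positive part of \(\log|1+\theta Z|\) is integrable with respect to \(P_r(\theta)\diff\theta\) and the law of \(Z\). So by Fubini's theorem and (\ref{eqn:poisson}),
\[\tfrac12\E\log(1+r^2Z^2)=\int\E\log|1+\theta Z|\,P_r(\theta)\diff\theta\leq C_sAr^s.\]
The left side is at least \(\frac12(\log2)\Pr(|Z|\geq1/r)\).
\end{proof}

\begin{lemma}\label{lem:poisson}
Let \(G=\SL(2,\R)\), \(\mu\in\cN\) and \(0<s<1\). Suppose that \(\ell(\theta)-\ell(0)\leq A|\theta|^s\) for real \(|\theta|\leq\delta\). Then \(\ell(ir)-\ell(0)\leq Cr^s\) for all \(r>0\), where \(C\) depends only on \(A\), \(\delta\), \(s\) and \(K\).
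\end{lemma}

\begin{proof}
Let \(M(z):=b_zg_n\cdots b_zg_1\), with the \(g_i\) i.i.d.\ of law \(\mu\). By (\ref{eqn:poisson}), every non-zero polynomial \(p\) satisfies \(\log|p(ir)|\leq\int\log|p|\,P_r\). Apply this to a matrix coefficient of \(M(z)\), between unit vectors, which attains \(\|M(ir)\|\) at \(z=ir\). We get \(\log\|M(ir)\|\leq\int\log\|M\|\,P_r\). Now take expectations, divide by \(n\), and let \(n\to\infty\). Since
\[0\leq n^{-1}\log\|M(\theta)\|\leq C+\log(1+|\theta|),\]
dominated convergence gives \(\ell(ir)\leq\int\ell\,P_r\). The same bound extends the hypothesis to all real \(\theta\), with a larger constant. The lemma follows.
\end{proof}

\end{document}
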